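\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf e}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\unc}{\mathrm{uncut}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\tO}{\widetilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Near-Optimal Bounds for Discrete $k$-means,\\ $\ell_1$ $k$-median, and Dense Max-Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

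\begin{document}
\maketitle

\begin{abstract}
Many approximation schemes guess how an optimal solution behaves on a sample of about $1/\eps^2$ elements. This gives running time $2^{\tO(1/\eps^2)}$ for dense Max-Cut, an exponent that has stood since the 1990s, and $2^{\tO(k/\eps^2)}$ for several versions of $k$-clustering. The known lower bounds have exponent only linear in $1/\eps$. For continuous Euclidean $k$-means, linear is the right answer, by recent work of Cohen-Addad, Karthik, Saulpic, and Schwiegelshohn and of Karthik and Minzer.

We show that for three basic problems the quadratic exponent is the right answer. Assuming that 3-SAT needs time $2^{n^{1-o(1)}}$, a $(1+\eps)$-approximation needs time $2^{(k/\eps^2)^{1-o(1)}}$ for $k$-median in the $\ell_1$ or Hamming metric, for Max-Cut on graphs of minimum degree $n/(2k)$, and for Euclidean $k$-means and $k$-median with centers chosen among the input points. The first two bounds hold along every tradeoff between $k\ge2$ and small $\eps$, and the third holds whenever $k\ge\eps^{-\Omega(1)}$. All three are matched by algorithms.

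In particular, the exponent $1/\eps^2$ in the schemes of Frieze and Kannan and of Mathieu and Schudy is optimal, for Max-Cut and for the dense constraint satisfaction problem of every nontrivial Boolean predicate.
\end{abstract}

\section{Introduction}

In $k$-clustering we choose $k$ centers for a point set $P$, and each point pays its distance ($k$-median) or squared distance ($k$-means) to the nearest center. In the \emph{continuous} version the centers may lie anywhere in the space. In the \emph{discrete} version they come from a given set, which is often $P$ itself.

For continuous Euclidean $k$-means, the mean of $O(1/\eps)$ random points of a cluster is a $(1+\eps)$-approximate center~\cite{IKI}. This leads to schemes running in time $2^{\tO(k/\eps)}\poly(n,d)$~\cite{FMS}. Cohen-Addad, Karthik, Saulpic, and Schwiegelshohn~\cite{CKSS} asked whether the exponent $k/\eps$ is necessary along the whole tradeoff between $k$ and $\eps$. They derived such a bound from a new hypothesis, XXH. Karthik and Minzer~\cite{KM} observed that XXH is false for the parameters needed, and reproved the bound from the Almost Exponential Time Hypothesis (Almost ETH). The exponent of that problem is therefore settled.

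However, $1/\eps$ samples suffice only because the mean is a stationary point of a smooth objective. A sample of size $s$ has error $1/\sqrt s$, and at such a point the error enters the cost only through its square. If the centers are restricted, or the metric is $\ell_1$, the error enters at first order, and sampling gives the exponent $k/\eps^2$.

The same $1/\eps^2$ appears in an older line of work. Dense Max-Cut has approximation schemes by Arora, Karger, and Karpinski~\cite{AKK} and Fernandez de la Vega~\cite{Vega}. Frieze and Kannan~\cite{FK} obtained time $2^{\tO(1/\eps^2)}$, this was extended to all dense Boolean constraint satisfaction problems (CSPs)~\cite{AVKK}, and Mathieu and Schudy~\cite{MS} removed the logarithmic factor. To our knowledge, the best lower bounds for all of these problems have exponent at most linear in $1/\eps$.

\begin{question}\label{q:main}
Is the quadratic dependence on $1/\eps$ an artifact of sampling, or is it needed by every algorithm?
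\end{question}

\subsection{Our Results}

We show that it is needed, and we determine the joint dependence on $k$ and $\eps$.

\begin{theorem}[Answer to Question~\ref{q:main}; informal statement]\label{thm:intro}
Assume Almost ETH, and let $\beta>0$. None of the following problems has a $(1+\eps)$-approximation running in time $2^{(k/\eps^2)^{1-\beta}}$ times a polynomial in the input size:
\begin{enumerate}
\item $k$-median in the $\ell_1$ metric, even for points in $\{0,1\}^d$;
\item discrete Euclidean $k$-means and $k$-median, even when the candidate centers are the input points;
\item Max-Cut on simple $n$-vertex graphs of minimum degree at least $n/(2k)$.
\end{enumerate}
Items 1 and 3 hold along every tradeoff between $k\ge2$ and small $\eps$. Item 2 holds whenever $k\ge\eps^{-\Omega(1)}$.
\end{theorem}

The formal statement is Theorem~\ref{thm:main}. Item 2 needs some lower bound on $k$, because the discrete problem is polynomial for constant $k$. It shows that restricting the centers of Euclidean $k$-means raises the exponent from $k/\eps$ to $k/\eps^2$. All three bounds are tight.

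\begin{theorem}\label{thm:alg}
Each problem in Theorem~\ref{thm:intro} has a randomized $(1+\eps)$-approximation running in time $2^{O(k\eps^{-2}\log(k/\eps))}$ times a polynomial in the input size.
\end{theorem}

Theorem~\ref{thm:alg} uses only known techniques, and we prove it to make the comparison exact. The case $k=2$ of our reduction has the following consequences.

\begin{corollary}\label{cor:dense}
Assume Almost ETH, and let $\beta>0$. None of the following can be done in time $2^{(1/\eps)^{2-\beta}}\poly(n)$:
\begin{enumerate}
\item estimating the maximum cut of an $n$-vertex graph within $\pm\eps n^2$;
\item estimating the optimum of an $n$-variable instance of Max-CSP$(\Pi)$, with negations allowed, within $\pm\eps n^r$, where $\Pi$ is any fixed $r$-ary Boolean predicate that depends on at least two variables;
\item estimating the cut norm of an $n\times n$ sign matrix within $\pm\eps n^2$;
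\item $(1+\eps)$-approximating the Gale--Berlekamp switching game, metric Max-Cut, or metric min-sum $2$-clustering.
\end{enumerate}
\end{corollary}

This matches the algorithms of~\cite{FK,AVKK,MS} for items 1--3, and that of Karpinski and Schudy~\cite{KS} for the switching game.

\subsection{Further Related Work}

\paragraph{Lower Bounds for Clustering.}
The closest earlier works are~\cite{CKSS,KM}. Karthik and Minzer obtain the exponent $k/\eps$ for continuous Euclidean $k$-means and $k$-median when $k\gg1/\eps$. They report supplementary results that remove this restriction and cover $\ell_1$, still with exponent $k/\eps$. For binary low-rank approximation of constant rank, which includes Hamming $2$-median, Ban et al.~\cite{Ban} gave a scheme with exponent $\tO(1/\eps^2)$ and a lower bound with exponent $1/\eps^{1-o(1)}$. Schemes for Hamming clustering appear in~\cite{OR,ABS}, for discrete Euclidean clustering in~\cite{Abb}, and for metric min-sum clustering in~\cite{KLRSZ}.

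\paragraph{Lower Bounds for Dense Instances.}
The dependence on the density, for fixed $\eps$, was studied in~\cite{FLP,MR,JKR}. Hadamard matrices were used to prove NP-hardness of the switching game~\cite{RV} and of Hamming $2$-median~\cite{Feige}. We use them in a similar role, to remove edge weights. We also recall a recent announcement, by Golowich as far as we remember, of an exponent quadratic in $1/\eps$ for Nash equilibria and free games over large alphabets. We could not consult it, and nothing here relies on it.

\paragraph{Euclidean Norms in Reductions.}
It is standard that Max-Cut maximizes the Euclidean norm of a signed sum of vectors; see~\cite{AN}. Embeddings of $\ell_2$ into other $\ell_p$ spaces have been used to transfer hardness for lattice problems~\cite{RR} and matrix norms~\cite{BGGLT}. A unit vector can hold $1/\gamma^2$ coordinates of size $\gamma$, and this underlies the quadratic exponent for learning halfspaces with margin $\gamma$~\cite{DKM}. Our reduction draws on all three ideas, and on the color coordinates of~\cite{CKSS}.

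\subsection{Organization of the paper}

Section~\ref{sec:tech} gives an overview and Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:son} proves hardness of an intermediate problem, and Section~\ref{sec:lb} derives the main theorem from it. Sections~\ref{sec:cor} and~\ref{sec:alg} prove Corollary~\ref{cor:dense} and Theorem~\ref{thm:alg}.

\section{Our Techniques}\label{sec:tech}

\subsection{Motivation and Technical Background}

\paragraph{Why Earlier Reductions Stop at $k/\eps$.}
Suppose that we encode a gap instance with $\Theta(km)$ constraints by $k$ clusters of $m$ nearly orthogonal unit vectors. Let $s$ be the sum of a cluster. Then $\|s\|_2^2=\Theta(m)$, and a constant gap changes $\|s\|_2^2$ by $\Theta(m)$. The continuous $k$-means cost of the cluster is $m-\|s\|_2^2/m$. The relative gap is therefore $\eps\approx1/m$, and we have encoded $k/\eps$ constraints.

\paragraph{Taking a Square Root.}
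Now force the center to be a unit vector. The cost becomes $2m-2\|s\|_2$, and the same gap changes it by $\Theta(\sqrt m)$. Hence $\eps\approx1/\sqrt m$, and we have encoded $k/\eps^2$ constraints. For sign vectors in Hamming space, the saving is proportional to $\|s\|_1$. If the coordinates behave like random signs, the central limit theorem makes this proportional to $\|s\|_2$. Finally, $\|s\|_1=\max_u\ip su$ over sign vectors $u$, and this dense bilinear form leads to Max-Cut.

\subsection{Proof Overview of Theorem~\ref{thm:intro}}

All reductions pass through one problem, which we call Sum-of-Norms. It has $k$ bins of $m$ items each. Every item lies in two bins and carries a sign vector. We choose a sign for each item so as to maximize the total $\ell_1$ norm of the $k$ signed sums.

We reduce to it from Max-Cut of bounded degree, with one item per half-edge. Each constraint lets two items of a common bin share a random coin. We then fill the bins with a large constant factor more dummy items, whose coins are private. This keeps every $\|s\|_2^2$ close to $m$, where the square root is almost linear. So the objective counts satisfied constraints, however they are distributed among the bins. In particular, we need neither expansion nor a coloring that is balanced for the optimal solution.

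For clustering, an item becomes two points with opposite vectors, and its sign says which point joins which of its two bins. Anchor points force exactly one center per bin. This step loses nothing, which is why the reduction also works when $k$ is much smaller than $1/\eps$.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notations.}
We write $a=b\pm c$ for $|a-b|\le c$, and set $\sgn(0)=1$. For vectors indexed by the set $\Omega$ we use the \emph{normalized} quantities $\ip fg=\E_{\omega}[f(\omega)g(\omega)]$ and $\|f\|_1=\E_\omega|f(\omega)|$. Point sets may contain repeated points. A \emph{$(1+\eps)$-estimate} is a number in $[\OPT,(1+\eps)\OPT]$. Any $(1+\eps)$-approximate solution yields one.

\begin{definition}
In \emph{$\ell_1$ $k$-median} we are given $P\subset\R^d$, and minimize $\sum_{p\in P}\min_{c\in C}\sum_j|p_j-c_j|$ over sets $C\subset\R^d$ of size at most $k$. In \emph{discrete Euclidean} $k$-median ($z=1$) and $k$-means ($z=2$) we are given $P,F\subset\R^d$, and minimize $\sum_{p\in P}\min_{c\in C}\|p-c\|_2^z$ over sets $C\subseteq F$ of size at most $k$.
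\end{definition}

ETH was recently refuted by algorithms running in time $2^{n^{1-o(1)}}$; see~\cite{MIT}. As in~\cite{KM}, we use the following weaker assumption, which those algorithms leave intact. It is equivalent to the Satisfiability Hypothesis of Stearns and Hunt~\cite{SH,MIT}.

\begin{hypothesis}[Almost ETH]
For every $\beta>0$, no algorithm decides 3-SAT formulas of size $s$ (variables plus clauses) in time $O(2^{s^{1-\beta}})$.
\end{hypothesis}

Our reductions are deterministic. If the hypothesis is assumed for randomized algorithms, then our lower bounds apply to them as well.

Let $\unc(G)$ be the minimum number of edges of $G$ left uncut by a bipartition. Dinur's PCP theorem with quasi-linear length~\cite{Dinur}, followed by the linear-size reductions of Papadimitriou and Yannakakis~\cite{PY}, gives the following standard statement.

\begin{theorem}[\cite{Dinur,PY}]\label{thm:pcp}
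There are an integer $\Delta\ge2$, a rational $\gamma\in(0,1)$, and a polynomial-time algorithm with the following behavior. It maps a 3-SAT formula of size $s$ to an integer $\tau$ and a loopless multigraph $G$ with $N_0=s^{1+o(1)}$ edges and all degrees in $[1,\Delta]$. If the formula is satisfiable, then $\unc(G)\le\tau$. Otherwise $\unc(G)\ge\tau+\gamma N_0$.
\end{theorem}

For constant $t$, a multiset $\mathcal H\subseteq\{\pm1\}^n$ on which any $t$ coordinates are independent and uniform can be built in time $\poly(n)$~\cite{ABI}. Such a space suffices for the central limit theorem.

\begin{lemma}[Folklore]\label{lem:clt}
For every $\eta>0$ there is an integer $t\ge2$ such that the following holds. If $h_1,\dots,h_n$ are $t$-wise independent uniform signs, $|\alpha_y|\le2$ for all $y$, and $V=\sum_y\alpha_y^2\ge t$, then
\[
\E\Big|\sum_y\alpha_yh_y\Big|=\big(\sqrt{2/\pi}\pm\eta\big)\sqrt V .
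\]
\end{lemma}
\begin{proof}
Otherwise, for each $t$ pick a counterexample and let $Z_t=V^{-1/2}\sum_y\alpha_yh_y$. Let $Z'_t$ be the same sum with fully independent signs. By Lindeberg's theorem $Z'_t$ converges in distribution to a standard Gaussian. By Hoeffding's inequality its tails are uniformly subgaussian, so all its moments converge too. The first $t$ moments of $Z_t$ and $Z'_t$ agree. By the method of moments, $Z_t$ also converges to a standard Gaussian. Since $\E Z_t^2=1$, the variables $|Z_t|$ are uniformly integrable. Hence $\E|Z_t|\to\sqrt{2/\pi}$, a contradiction.
\end{proof}

\section{The Sum-of-Norms Problem}\label{sec:son}

\begin{definition}[Sum-of-Norms]
Let $k$ be even. A \emph{$(k,m)$-instance} has $k/2$ left bins, $k/2$ right bins, a set $X$ of $km/2$ items, and a finite set $\Omega$. Each item $x$ has a left bin $a(x)$, a right bin $b(x)$, and a vector $w_x\in\{\pm1\}^\Omega$. The set $X_i$ of items in bin $i$ has size exactly $m$. For $\sigma\in\{\pm1\}^X$ let $s_i(\sigma)=\sum_{x\in X_i}\sigma_xw_x$. The value of the instance is
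\[
\val=\max_{\sigma}\sum_{i=1}^k\|s_i(\sigma)\|_1\ \le\ km .
\]
\end{definition}

\begin{fact}\label{fact:dual}
We have $\val=\max\sum_{x}|\ip{w_x}{u_{a(x)}-u_{b(x)}}|$, where the maximum is over $u_1,\dots,u_k\in\{\pm1\}^\Omega$. It is attained with each $u_i$ in the set $U_i=\{\sgn(s_i(\sigma)):\sigma\in\{\pm1\}^X\}$, which has size at most $2^m$.
\end{fact}
\begin{proof}
We have
\[
\sum_x\sigma_x\ip{w_x}{u_{a(x)}-u_{b(x)}}=\sum_{i\text{ left}}\ip{s_i(\sigma)}{u_i}+\sum_{i\text{ right}}\ip{s_i(-\sigma)}{u_i}.
\]
Maximize the left side over $\sigma$ first, and the right side over the $u_i$ first.
\end{proof}

\begin{theorem}\label{thm:son}
There are constants $\theta,\zeta>0$ and $m_0$, and a deterministic algorithm with the following behavior. It takes a pair $(G,\tau)$ from Theorem~\ref{thm:pcp}, an even $k\ge2$, and $m\ge m_0$ with $\theta km\ge N_0$. In time $\poly(km)$ it outputs a $(k,m)$-instance and a rational $T$ such that:
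\begin{description}
\item[Completeness:] If $\unc(G)\le\tau$, then $\val\ge T+\zeta k\sqrt m$.
\item[Soundness:] If $\unc(G)\ge\tau+\gamma N_0$, then $\val\le T$.
\item[Near-orthogonality:] Every $u\in\{\pm1\}^\Omega$ satisfies $\sum_{x\in X}\ip{w_x}u^2\le2$.
\end{description}
\end{theorem}

\subsection{Construction of the instance}

Set $\theta=\gamma/(1000\Delta^3)$ and $\zeta=\gamma\theta/(4\Delta)$. Let $t$ be given by Lemma~\ref{lem:clt} for $\eta=\theta^2$, and let $m_0=\max\{2t,2/\theta\}$. Replace $G=(V,E)$ by $\lfloor\theta km/N_0\rfloor$ disjoint copies of itself, and multiply $\tau$ by the same number. The new number $N$ of edges satisfies
\[
k\le\theta km/2\le N\le\theta km,
\]
and the two cases are now $\unc(G)\le\tau$ and $\unc(G)\ge\tau+\gamma N$.

\paragraph{Items and Bins.}
Distribute the vertices as evenly as possible among the left bins, and the edges as evenly as possible among the right bins. For each edge $e$ and each endpoint $v$ of $e$, create a \emph{real} item $(v,e)$. It lies in the bin of $v$ and in the bin of $e$. As $|V|\le2N$, each bin has at most
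\begin{equation}\label{eq:load}
\Delta(4N/k+1)\le5\Delta\theta m\le m/2
\end{equation}
real items. The two sides have the same number of free places, so we can add \emph{dummy} items until each bin has exactly $m$ items.

\paragraph{Constraints.}
A constraint is a pair $\{x,y\}$ of real items with a sign $J_{xy}$. It is satisfied when $\sigma_x\sigma_y=J_{xy}$. We put a constraint of sign $+1$ on every two items with the same vertex, and a constraint of sign $-1$ on the two items of every edge. Let $K$ be the number of constraints, and let $\viol(\sigma)$ be the number that $\sigma$ violates.

\begin{fact}\label{fact:viol}
$\min_\sigma\viol(\sigma)=\unc(G)$.
\end{fact}
\begin{proof}
Given a bipartition, give $(v,e)$ the sign of the side of $v$. Only the constraints of uncut edges are violated. Conversely, given $\sigma$, give each vertex the majority sign of its items. If $j$ items of $v$ disagree with that sign, then $j(\deg(v)-j)\ge j$ constraints at $v$ are violated. Every uncut edge either has a disagreeing item or violates its own constraint. So at most $\viol(\sigma)$ edges are uncut.
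\end{proof}

The two items of a constraint have one or two bins in common. Form a multigraph on $X$ containing each constraint twice in the first case and once in the second. Thus, for every constraint,
\begin{equation}\label{eq:twice}
(\text{number of copies})\times(\text{number of common bins})=2 .
\end{equation}
This multigraph has maximum degree at most $2\Delta$. Split it greedily into $4\Delta$ matchings $M_1,\dots,M_{4\Delta}$, some of which may be empty.

\paragraph{Vectors.}
Order the items arbitrarily. Let $\mathcal H\subseteq\{\pm1\}^X$ be a $t$-wise independent space, and let $\Omega=[4\Delta]\times\mathcal H$. Define
\[
w_x(\xi,h)=\begin{cases}J_{xy}\,h_y&\text{if $M_\xi$ matches $x$ to an earlier item $y$,}\\ h_x&\text{otherwise.}\end{cases}
\]

\subsection{Completeness and Soundness Analysis}

Define $\Psi(j)=\sqrt{2/\pi}\,\big(k\sqrt m+\frac{K-2j}{2\Delta\sqrt m}\big)$.

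\begin{lemma}\label{lem:linear}
Every $\sigma\in\{\pm1\}^X$ satisfies $\sum_i\|s_i(\sigma)\|_1=\Psi(\viol(\sigma))\pm0.11\,\zeta k\sqrt m$.
\end{lemma}
\begin{proof}
Fix a bin $i$ and an index $\xi$. Let
\[
R_{i,\xi}=\sum_{\{x,y\}\in M_\xi,\ x,y\in X_i}J_{xy}\sigma_x\sigma_y ,
\]
and write $s_i(\sigma)(\xi,h)=\sum_y\alpha_yh_y$. A pair of $M_\xi$ that lies inside $X_i$ contributes a single coefficient $\sigma_y+J_{xy}\sigma_x$, whose square is $2+2J_{xy}\sigma_x\sigma_y$. Every other item of $X_i$ contributes a coefficient $\pm1$, on a coin that no other item of $X_i$ uses. Hence
\[
|\alpha_y|\le2\qquad\text{and}\qquad\sum_y\alpha_y^2=m+2R_{i,\xi}.
\]
By~\eqref{eq:load} we have $|2R_{i,\xi}|\le5\Delta\theta m\le m/2$, so Lemma~\ref{lem:clt} applies. Using also $\sqrt{1+y}=1+y/2\pm y^2$ for $|y|\le1/2$, we get
\begin{align*}
\E_h|s_i(\sigma)(\xi,h)|&=\sqrt{2/\pi}\,\sqrt{m+2R_{i,\xi}}\ \pm\ 2\theta^2\sqrt m\\
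&=\sqrt{2/\pi}\,\Big(\sqrt m+\frac{R_{i,\xi}}{\sqrt m}\Big)\ \pm\ 26\Delta^2\theta^2\sqrt m .
\end{align*}
By~\eqref{eq:twice}, $\sum_{i,\xi}R_{i,\xi}=2(K-2\viol(\sigma))$. Average over the $4\Delta$ values of $\xi$, sum over $i$, and note that $26\Delta^2\theta^2=0.104\,\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:son}]
The function $\Psi$ is decreasing. So Fact~\ref{fact:viol} and Lemma~\ref{lem:linear} give $\val=\Psi(\unc(G))\pm0.11\,\zeta k\sqrt m$. Since $N\ge\theta km/2$,
\[
\Psi(\tau)-\Psi(\tau+\gamma N)=\sqrt{2/\pi}\,\frac{\gamma N}{\Delta\sqrt m}\ge1.5\,\zeta k\sqrt m .
\]
Completeness and soundness follow for any rational $T$ with $T-\Psi(\tau+\gamma N)$ between $0.11\,\zeta k\sqrt m$ and $0.3\,\zeta k\sqrt m$.

For near-orthogonality, fix $\xi$. The functions $h\mapsto h_y$ are orthonormal on $\mathcal H$, and each is used by at most two items. Bessel's inequality gives $\sum_x(\E_h[w_x(\xi,h)u(\xi,h)])^2\le2$. Average over $\xi$ and apply Jensen's inequality.
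\end{proof}

\section{Conditional Lower Bounds for Clustering and Max-Cut}\label{sec:lb}

A \emph{tradeoff curve} is a sequence $(k_\ell,\eps_\ell)_{\ell\ge1}$ in which $k_\ell\ge2$ and $1/\eps_\ell$ are integers computable in time $\poly(\ell)$, and $\ell\le k_\ell/\eps_\ell^2\le\ell^{1+o(1)}$. Constant $k$, constant $\eps$, and $k\approx\eps^{-a}$ for any rational $a>0$ are all examples.

\begin{theorem}[Fine-Grained Hardness of Approximation]\label{thm:main}
There is a constant $\eps_0>0$ such that the following holds under Almost ETH. Fix $\beta>0$ and a tradeoff curve with all $\eps_\ell\le\eps_0$. For none of the following problems can a $(1+\eps)$-estimate be computed, for all $(k,\eps)$ on the curve, in time $2^{(k/\eps^2)^{1-\beta}}$ times a polynomial in the input size:
\begin{enumerate}
\item $\ell_1$ $k$-median with $P\subseteq\{0,1\}^d$;
\item discrete Euclidean $k$-means or $k$-median with $F=P$, provided that $k_\ell\ge\eps_\ell^{-\alpha}$ for some constant $\alpha>0$ and all large $\ell$;
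\item Max-Cut on simple $n$-vertex graphs of minimum degree at least $n/(2k)$.
\end{enumerate}
\end{theorem}

We give one reduction for each item, starting from an instance of Theorem~\ref{thm:son}, and combine them in Section~\ref{sec:together}. In the two clustering reductions $k$ may be odd. In that case we start from a $(k-1,m)$-instance and add one empty bin. This changes neither $\val$ nor Fact~\ref{fact:dual}.

\subsection{$k$-median in the $\ell_1$ Metric}

\paragraph{Construction of the Point Set.}
For $A\subseteq[k]$ and $w\in\{\pm1\}^\Omega$, let $(A,w)$ denote the $0/1$ string made of $2|\Omega|$ copies of the indicator of $A$, followed by $(\mathbf1+w)/2$. We measure distances in units of $|\Omega|$. The distance between $(A,w)$ and $(A',w')$ is then
\[
2|A\triangle A'|+\tfrac12\big(1-\ip w{w'}\big).
\]
For each item $x$, the set $P$ contains the two \emph{item points} $(\{a(x),b(x)\},\pm w_x)$. For each bin $i$, it contains $9m$ copies of the pair of \emph{anchors} $(\{i\},\pm\mathbf 1)$.

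\begin{lemma}\label{lem:hamming}
The optimal cost is $9km+5|X|-\val/2$.
\end{lemma}
\begin{proof}
\emph{Completeness.} Call a solution \emph{canonical} if its centers are $(\{i\},u_i)$ for $i\in[k]$. In such a solution an anchor is within distance $1$ of the center of its bin, and at distance at least $4$ from the others. So each pair of anchors pays exactly $1$. An item point is within distance $3$ of the centers of its two bins, and at distance at least $6$ from the others. So the two points of $x$ together pay $5-\frac12|\ip{w_x}{u_{a(x)}-u_{b(x)}}|$. By Fact~\ref{fact:dual}, the best canonical solution has the stated cost.

\emph{Soundness.} The coordinatewise majority of a cluster, with ties broken to $0$, is an optimal center for it. So some optimal solution has $k$ centers, possibly repeated, of the form $(A,u)$. For each bin $i$ that has a center with $A=\{i\}$, keep one such center. Call the other bins \emph{missing} and the other centers \emph{spare}. There are equally many of each, say $j$. Replace the spare centers by the centers $(\{i\},\mathbf 1)$ of the missing bins $i$. The result is canonical, and the cost changes as follows.
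\begin{itemize}
\item A pair of anchors of a missing bin paid at least $4$ and now pays $1$. This saves at least $27mj$.
\item A pair of anchors of any other bin $i$ now pays $1$. It paid at least $1$ before, unless a spare center had $A=\{i\}$. This loses at most $9mj$.
\item An item point now pays at most $3$. Its cost rises only if it was served by a spare center with $|A\triangle\{a(x),b(x)\}|\le1$. Then $|A|\le3$ and $A$ contains a bin of $x$. So each spare center affects at most $6m$ item points, and this loses at most $18mj$.
\end{itemize}
The total cost does not increase, so some canonical solution is optimal.
\end{proof}

\subsection{Discrete Euclidean $k$-means and $k$-median}

\paragraph{Construction of the Point Set.}
We start in $\R^k\times\R^\Omega$, with the normalized inner product on the second factor. The \emph{facilities} of bin $i$ are the points $(2\e_i,u)$ with $u\in U_i$. Let $W$ be the total number of facilities, so that $k\le W\le k2^m$. The \emph{clients} are the two item points $(2\e_{a(x)}+2\e_{b(x)},\pm w_x)$ of each item $x$, and $2m$ anchors $(2\e_i,0)$ for each bin $i$.

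Make $W$ \emph{replicas} of each client. Give each replica a new coordinate, in which it equals $4$ and all other points equal $0$. Let $P=F$ consist of all replicas and all facilities. (To obtain integer points with the standard norm, repeat each coordinate outside $\Omega$ exactly $|\Omega|$ times. This only rescales distances.) The size of the instance is $2^{O(m)}\poly(k)$.

The squared distance from a replica to a facility $(2\e_i,u)$ is as follows.
\begin{center}
\begin{tabular}{l|cc}
replica of & $i$ is one of its bins & $i$ is another bin\\\hline
an anchor & $17$ & $25$\\
an item point with vector $\pm w_x$ & $22\mp2\ip{w_x}u\in[20,24]$ & in $[28,32]$
\end{tabular}
\end{center}
Two replicas are at squared distance at least $32$, and two facilities at squared distance at most $12$.

\begin{lemma}\label{lem:discrete}
Let $z\in\{1,2\}$, let $B=2km\cdot17^{z/2}+2|X|\cdot22^{z/2}$, and let $\lambda=z\cdot22^{z/2-1}$. The optimal cost is $W(B-\lambda\cdot\val\pm18k)$.
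\end{lemma}
\begin{proof}
\emph{Restricting to facilities.} Let $\OPT'$ be the least cost of serving one replica of each client with at most $k$ facilities. Then $\OPT\le W\cdot\OPT'+12W$. Conversely, take any solution and move each center that is a replica to an arbitrary facility. A replica served by another replica does not lose, by the distances above. The at most $k$ replicas that were centers lose at most $32$ each. So $W\cdot\OPT'\le\OPT+32k$. It follows that $|\OPT/W-\OPT'|\le32\le16k$.

\emph{One center per bin.} Take a solution attaining $\OPT'$, and suppose that $j$ bins have no center. Keep one center in every other bin, drop the remaining centers (at most $j$), and open one facility in each of the $j$ bins. The anchors of these bins save $2mj(25^{z/2}-17^{z/2})$, and the other anchors are unaffected. An item point loses only if it was served by a dropped center in one of its own bins. So the item points lose at most $2mj(24^{z/2}-20^{z/2})$, which is no more than the saving. We may therefore assume that the centers are $(2\e_i,u_i)$ for $i\in[k]$.

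\emph{Cost of the clustering.} Let $g(y)=(22-2y)^{z/2}$. On $[-1,1]$ it is decreasing, and $g(y)=g(0)-\lambda y\pm y^2$. For an item $x$, let $y=\ip{w_x}{u_{a(x)}}$ and $y'=\ip{w_x}{u_{b(x)}}$. Its two points pay
\[
g(\max\{y,y'\})+g(-\min\{y,y'\})=2g(0)-\lambda|y-y'|\pm(y^2+y'^2).
\]
By near-orthogonality, the error terms sum to at most $2k$. Adding the anchors and using Fact~\ref{fact:dual}, we get $\OPT'=B-\lambda\cdot\val\pm2k$.
\end{proof}

\subsection{Max-Cut in Graphs of Density $1/k$}

Here $k$ is even. Let $D=m|\Omega|$, and let $M$ be the least power of two with $M\ge m^2$.

\paragraph{Construction of the Graph.}
Create $|\Omega|$ \emph{rows} for each item, and $m$ \emph{columns} for each pair $(i,\omega)\in[k]\times\Omega$. \emph{Block} $i$ consists of the $D$ rows of the items in $X_i$ and the $D$ columns of the pairs $(i,\omega)$. If $y$ is a row of $x\in X_i$ and $y'$ is a column of $(i,\omega)$, set $A_{yy'}=w_x(\omega)$.

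We first define a weighted graph. Every row or column $y$ gives two vertices $y^+$ and $y^-$. Each block adds the following weights:
\begin{itemize}
\item weight $1/2$ on every pair of its row vertices, and on every pair of its column vertices;
\item weight $1$ on $\{y^\rho,y'^{\rho'}\}$, for each of its rows $y$ and columns $y'$, and all signs with $\rho\rho'=-A_{yy'}$.
\end{itemize}
A row lies in two blocks and a column in one, so all weights are in $\{0,1/2,1\}$. There are $3kD$ vertices and the total weight is $k(4D^2-D)$. Every weighted degree is at least $(2D-1)/2+D\ge3D/2$.

To get a simple graph $G'$, replace each vertex by a cloud of $M$ vertices. Replace a pair of weight $1$ by a complete bipartite graph. Replace a pair of weight $1/2$ by the bipartite graph of the $+1$ entries of the $M\times M$ Sylvester--Hadamard matrix $H$. Every row and column of $H$ has at least $M/2$ such entries. So $G'$ has $n=3kDM$ vertices and minimum degree at least $3DM/2=n/(2k)$.

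\begin{lemma}\label{lem:maxcut}
The maximum cut and the maximum bisection of $G'$ both have size
\[
\frac{(DM)^2}{m}\,(2km+\val\pm4k).
\]
\end{lemma}
\begin{proof}
\emph{The weighted graph.} Represent a cut by a $\pm1$ function $f$. Its weight is $\frac12(k(4D^2-D)-Q(f))$, where $Q(f)$ is the weighted sum of $f(v)f(v')$ over all pairs. Write $f(y^\pm)=p_y\pm q_y$, so that $p_y,q_y\in\{-1,0,1\}$.

Fix a block, and let $S$ and $S'$ be the sums of $p_y$ over its rows and over its columns. Its row pairs contribute $S^2-D/2$ to $Q(f)$, and its column pairs contribute $S'^2-D/2$. A row $y$ and a column $y'$ contribute $2p_yp_{y'}-2A_{yy'}q_yq_{y'}$. So the block contributes
\[
(S+S')^2-D-2\sum_{y,y'}A_{yy'}q_yq_{y'} .
\]
Let $\sigma_x\in[-1,1]$ be the average of $q$ over the rows of $x$, and let $u_i(\omega)\in[-1,1]$ be its average over the columns of $(i,\omega)$. Summing over all blocks,
\[
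\sum A_{yy'}q_yq_{y'}=\frac{D^2}m\sum_i\ip{s_i(\sigma)}{u_i}\le\frac{D^2}m\val ,
\]
because a bilinear form on a cube is maximized at a vertex. Hence every cut has weight at most $2kD^2+D^2\val/m$. Equality holds when $p=0$ and $q$ is given by optimal signs $\sigma$ and $u$. That cut is a bisection.

\emph{Removing the weights.} The spectral norm of $H$ is $\sqrt M$, so the entries of any submatrix sum to at most $M^{3/2}$ in absolute value. Consider a pair of weight $1/2$ and any cut of $G'$. The number of cut edges between the two clouds is within $M^{3/2}$ of half the number of separated pairs between them. There are at most $4kD^2$ pairs of weight $1/2$, so the total error is at most $4k(DM)^2/m$.

Up to this error, the size of the cut is $M^2$ times the expected weight of a random cut of the weighted graph. In that random cut, each vertex independently takes the side of a random member of its cloud. The expectation is at most the maximum found above. It equals the maximum for the bisection of $G'$ that lifts the optimal bisection.
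\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:together}

We have $\val\le km$, $|X|\le km/2$, $B\le56km$, and $1/5\le\lambda\le2$. So Lemmas~\ref{lem:hamming}, \ref{lem:discrete} and~\ref{lem:maxcut} give an absolute constant $C$ with the following property. In each reduction, a $(1+\eps)$-estimate of the optimum determines $\val$ up to an additive error of
\begin{equation}\label{eq:error}
C(\eps km+k).
\end{equation}
Given $(k,\eps)$, let $k'=2\lfloor k/2\rfloor$ and $m=\lfloor(\zeta/(10C\eps))^2\rfloor$. Choose $\eps_0$ so that $\eps\le\eps_0$ implies $m\ge\max\{m_0,(10C/\zeta)^2\}$. Then~\eqref{eq:error} is at most $\zeta k\sqrt m/5$. This is less than half of the gap $\zeta k'\sqrt m$ in Theorem~\ref{thm:son}.

Now take a 3-SAT formula of size $s$, and apply Theorem~\ref{thm:pcp}. Since $k'm=\Theta(k/\eps^2)$, we can choose $\ell=\Theta(N_0)$ so that $(k,\eps)=(k_\ell,\eps_\ell)$ satisfies $\theta k'm\ge N_0$. Note that $k/\eps^2=s^{1+o(1)}$. Apply Theorem~\ref{thm:son} with $(k',m)$, then the relevant reduction, and then the assumed algorithm. Its answer decides the formula.

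For items 1 and 3 the reduction takes time $\poly(s)$, so the total time is $2^{s^{1-\beta+o(1)}}\poly(s)$. For item 2 there is an additional factor $2^{O(m)}$. There $k\ge\eps^{-\alpha}$ gives $m=O\big((k/\eps^2)^{2/(2+\alpha)}\big)$. In all cases the total time is $2^{s^{1-\Omega(1)}}$, contradicting Almost ETH. \qed

\section{Lower Bounds for Dense Instances: Proof of Corollary~\ref{cor:dense}}\label{sec:cor}

Take $k=2$. By the argument of Section~\ref{sec:together}, it suffices to recover $\val$ up to an additive $O(\eps m+1)$ from an instance of polynomial size.

\paragraph{Cuts and Metrics.}
The graph $G'$ has $n=6DM$ vertices, so item 1 follows from Lemma~\ref{lem:maxcut}. Next, put distance $2$ on the edges of $G'$ and distance $1$ on the other pairs. This is a metric, in which a cut $(Y,\overline Y)$ has weight $|Y||\overline Y|$ plus its size in $G'$. So the maximum weight, minus $n^2/4$, lies between the maximum bisection and the maximum cut of $G'$. Min-sum $2$-clustering minimizes the total distance inside the two parts, which is a known total minus the cut weight. Both optima are at most $n^2$, so a $(1+\eps)$-estimate of either has additive error at most $\eps n^2$. Lemma~\ref{lem:maxcut} applies again.

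\paragraph{Matrices.}
Let $A$ be the $D\times D$ sign matrix of the first block. Both bins contain all items, so
\[
\nu:=\max_{q,q'\in[-1,1]^D}q^{\mathsf T}Aq'=\frac{D^2}{2m}\val .
\]
It suffices to estimate $\nu$ within $O(\eps D^2)$. The cut norm is the largest absolute value of the sum of a submatrix. For $\left(\begin{smallmatrix}A&-A\\-A&A\end{smallmatrix}\right)$ it equals $\nu$, which proves item 3. The switching game asks for the least number of $-1$ entries obtainable by negating rows and columns. For $A$ this is $(D^2-\nu)/2$, which completes item 4.

\paragraph{Predicates.}
Let $\Pi:\{\pm1\}^r\to\{0,1\}$ depend on at least two variables. Then it has a Fourier coefficient $\widehat\Pi(I)\ne0$ with $|I|\ge2$, and we may assume that $1,2\in I$. Create variables $f_j(y)$ for $j\in[r]$ and $y\in[D]$. For every $(y_1,\dots,y_r)\in[D]^r$ and every $\rho\in\{\pm1\}^r$ with $\prod_{j\in I}\rho_j=A_{y_1y_2}$, add the constraint $\Pi(\rho_1f_1(y_1),\dots,\rho_rf_r(y_r))$.

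Summing over $\rho$ cancels all Fourier terms except those of $\emptyset$ and $I$. So the number of satisfied constraints is
\[
2^{r-1}\Big(D^r\,\widehat\Pi(\emptyset)+\widehat\Pi(I)\sum_{y_1,\dots,y_r}A_{y_1y_2}\prod_{j\in I}f_j(y_j)\Big).
\]
Its maximum is $2^{r-1}D^{r-2}\big(D^2\,\widehat\Pi(\emptyset)+|\widehat\Pi(I)|\,\nu\big)$. There are $rD$ variables, so item 2 follows. \qed

\section{Matching Algorithms: Proof of Theorem~\ref{thm:alg}}\label{sec:alg}

We may assume $\eps\le1/2$.

\subsection{Clustering}

We use sampling and peeling as in~\cite{IKI,KSS,ABS}. Let $\kappa(p,c)$ be the cost of serving $p$ from $c$, and let $\kappa(Q,C)=\sum_{p\in Q}\min_{c\in C}\kappa(p,c)$.

In all three clustering problems, $\kappa(p,c)=\|\varphi(p)-\varphi(c)\|^2$ for some map $\varphi$ into a Hilbert space. Indeed, $|a-b|=\int(\mathbf 1_{y<a}-\mathbf 1_{y<b})^2\,dy$ for reals $a$ and $b$. An $\ell_1$ distance is a sum of such terms, and an $\ell_2$ distance is proportional to their average over Gaussian projections. We use $\varphi$ only in the analysis. The best single center for a given set can be found in polynomial time, by coordinatewise medians or by trying all of $F$.

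Set $\eta=\eps/13$ and $s=\lceil32/\eta^2\rceil$.

\begin{lemma}\label{lem:sample}
Let $\hat c$ be a best center for $s$ independent uniform samples from $Q$. With probability at least $1/2$, we have $\kappa(Q,\hat c)\le(1+\eta)\kappa(Q,c)$ for every allowed center $c$.
\end{lemma}
\begin{proof}
Let $\mu$ and $V$ be the mean and variance of $\varphi(Q)$, so that $\kappa(Q,c)=|Q|(V+\|\mu-\varphi(c)\|^2)$. Let $\hat\mu$ be the sample mean. By the same identity, $\varphi(\hat c)$ is closest to $\hat\mu$ among the images of allowed centers. We have $\E\|\hat\mu-\mu\|^2=V/s$, so $\|\hat\mu-\mu\|^2\le2V/s$ with probability at least $1/2$. In that case, writing $a=\|\mu-\varphi(c)\|$, the triangle inequality gives
\[
V+\|\mu-\varphi(\hat c)\|^2\le V+\big(a+\sqrt{8V/s}\big)^2\le\big(1+\sqrt{8/s}+8/s\big)(V+a^2)\le(1+\eta)(V+a^2).\qedhere
\]
\end{proof}

\paragraph{The Algorithm.}
A trial has $k$ rounds. In each round, choose $r$ uniformly from $\{1,2,4,\dots,2^{\lceil\log_2n\rceil}\}$, where $n=|P|$. Let $R$ be the $\min\{r,n\}$ points that are most expensive for the current centers. Sample $s$ points of $R$ independently, and add a best center for the sample. We run many trials and return the best solution.

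\paragraph{Analysis.}
Let $P_1,P_2,\dots$ be the nonempty optimal clusters in nonincreasing order of size, with centers $c_i$ and costs $o_i$. Let $C_i$ be the set of centers after round $i$. Call round $i$ \emph{successful} if
\[
\kappa(P_i,C_i)\le(1+9\eta)o_i+4\eta\,\OPT/k .
\]
If all these rounds succeed, the total cost is at most $(1+\eps)\OPT$.

Suppose that the rounds before $i$ succeeded, so that the earlier clusters together pay at most $2\OPT$. Suppose also that $r$ is the least available value that is at least $\min\{n,2k|P_i|/\eta\}$. Then $|R|\le4k|P_i|/\eta$, and $R=P$ when $i=1$. If $R\ne P$, then $R$ contains at least $2k|P_i|/\eta-k|P_i|\ge k|P_i|/\eta$ points of earlier clusters. So every point outside $R$ pays at most
\[
\delta:=\frac{2\eta\,\OPT}{k|P_i|}.
\]
Let $Q=P_i\cap R$. The points of $P_i\setminus Q$ pay at most $2\eta\,\OPT/k$ in total.

\emph{Case 1: $|Q|\ge\eta^2|P_i|$.} All samples fall in $Q$ with probability at least $(\eta^3/(4k))^s$. Conditioned on this, the round succeeds with probability at least $1/2$, by Lemma~\ref{lem:sample}.

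\emph{Case 2: $|Q|<\eta^2|P_i|$.} Each $p\in P_i\setminus Q$ satisfies $\kappa(c_i,C_{i-1})\le2\kappa(p,c_i)+2\delta$. These points make up at least half of $P_i$, so $\kappa(c_i,C_{i-1})\le4o_i/|P_i|+2\delta$. Each $p\in Q$ pays at most $(1+\eta)\kappa(p,c_i)+(2/\eta)\kappa(c_i,C_{i-1})$. Hence
\[
\kappa(Q,C_{i-1})\le(1+9\eta)o_i+8\eta^2\,\OPT/k,
\]
and the round succeeds whichever center is added.

A trial therefore succeeds with probability at least $\big((\eta^3/(4k))^s/(2\log_2n+4)\big)^k$. Since $(2\log_2n+4)^k\le2^{O(k\log k)}n$, the claimed running time suffices for success probability $0.9$.

\subsection{Max-Cut}

We enumerate over a low-rank approximation, in the manner of~\cite{FK}. Let $A$ be the adjacency matrix and let $\eta=\eps/4$. The degree condition gives $|E|\ge n^2/(4k)$. Let $\lambda_1,\dots,\lambda_r$ be the eigenvalues of absolute value at least $\eta|E|/n$, with orthonormal eigenvectors $v_1,\dots,v_r$. The squares of all eigenvalues sum to $2|E|$. Hence $r\le8k/\eta^2$ and $\sum_{j\le r}|\lambda_j|\le2n/\eta$. Moreover, every $f\in[-1,1]^n$ satisfies
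\[
f^{\mathsf T}Af=\sum_{j\le r}\lambda_j(v_j^{\mathsf T}f)^2\pm\eta|E| .
\]
Let $f^*$ be an optimal cut and let $\delta=\eta^2/(16k)$. For each $j$, guess an interval of length $\delta\sqrt n$ containing $v_j^{\mathsf T}f^*$. There are $O(1/\delta)^r$ guesses. By linear programming, find $f\in[-1,1]^n$ with each $v_j^{\mathsf T}f$ in its interval. Each square then differs from that of $f^*$ by at most $2\delta n$, so
\[
f^{\mathsf T}Af\le f^{*\mathsf T}Af^*+4\delta n^2/\eta+2\eta|E|\le f^{*\mathsf T}Af^*+3\eta|E| .
\]
As $A$ has zero diagonal, we can round the coordinates of $f$ to $\pm1$ one at a time without increasing $f^{\mathsf T}Af$. A cut $f$ has size $|E|/2-f^{\mathsf T}Af/4$, so we lose at most $3\eta|E|/4$. Computing eigenvectors to inverse polynomial precision keeps the loss below $\eta|E|\le\eps\,\OPT/2$. This gives a $(1+\eps)$-approximation. \qed

\end{document}
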